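\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jump}[1]{\left\llbracket #1 \right\rrbracket}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\ep}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\BB}{\mathbf B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\wt}{\mathsf m}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
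\newtheorem{thm}[lem]{Theorem}

\title{Non-uniqueness of classical solutions for two compressible,\\ inviscid fluids with a free interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Euler equations for two compressible, inviscid fluids separated by a free interface, with or without gravity. Guo and Tice proved that this problem is ill-posed, in the sense that its solutions cannot be estimated by their data. We prove that the solutions are not even determined by their data. For any two distinct polytropic pressure laws, not both isothermal, there are planar initial data that launch infinitely many classical solutions. The interface of each solution is $C^\infty$, and the density and velocity are $C^\infty$ up to the interface and up to the initial time. In particular, the full Euler equations of an ideal gas have non-unique piecewise smooth solutions with no shocks and no entropy production. The proof constructs a cascade from infinitely high frequency. Interface waves are amplified by parametric resonance with a sound wave, and each generation of waves seeds the next through the nonlinearity.
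\end{abstract}

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}

Our subject is the uniqueness of classical solutions for two compressible, immiscible, inviscid fluids. We work in the slab $\Omega=\mathbb T\times(-\ell_-,\ell_+)$, with coordinates $(x,y)$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. A solution in $\Omega$ is also a three-dimensional solution that is independent of the second horizontal variable, so our results hold in three dimensions as well.

The interface is a graph $y=h(t,x)$, and the fluids occupy $\Omega_\pm(t)=\{\pm(y-h)>0\}$. There they satisfy
\begin{equation}\label{euler}
\begin{cases}
\dt\rho_\pm+\diverge(\rho_\pm u_\pm)=0,\\
\rho_\pm(\dt u_\pm+u_\pm\cdot\nabla u_\pm)+\nabla P_\pm(\rho_\pm)=-g\rho_\pm e_2,
\end{cases}
\end{equation}
where $g\ge0$. The vertical velocity vanishes on the two walls, and on the interface
\begin{equation}\label{jumps}
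\dt h=u_\pm\cdot(-\dx h,1),\qquad P_+(\rho_+)=P_-(\rho_-).
\end{equation}
We take $P_\pm(\rho)=K_\pm\rho^{\gamma_\pm}$ with $K_\pm>0$ and $\gamma_\pm\ge1$, and we assume that
\begin{equation}\label{hyp}
P_+\ne P_-\quad\text{and}\quad\max(\gamma_+,\gamma_-)>1.
\end{equation}
A solution is \emph{smooth on $[0,T]$} if $h\in C^\infty([0,T]\times\mathbb T)$ and if $\rho_\pm>0$ and $u_\pm$ are $C^\infty$ on the closures of their space-time domains. We write $\jump f=f_+-f_-$.

\subsection{A critical steady state}\label{steady}

Gravity and the walls will be restored at the end of the proof, so for now we ignore both. Fix a pressure $p_0>0$. Let $\rho_\pm$ and $c_\pm$ be the corresponding densities and sound speeds, so that $\rho_\pm c_\pm^2=\gamma_\pm p_0$. A half turn of the plane exchanges the fluids. We may therefore assume that either $\gamma_+>\gamma_-$, or else $\gamma_+=\gamma_-$ and $c_+>c_-$.

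A flat interface with constant velocities $(U_\pm,0)$ is a steady state. We take $U_\pm=\pm c_\pm M_\pm$ and choose the Mach numbers $M_\pm>1$ as follows. The function
\[
\Psi(M)=\frac{M^2}{\sqrt{M^2-1}}
\]
decreases from $\infty$ to $2$ on $(1,\sqrt2]$ and then increases to $\infty$. The equation $\gamma_-\Psi(M')=\gamma_+\Psi(M)$ has two smooth branches of solutions, $M'=M^\flat(M)$ and $M'=M^\sharp(M)$. If $\gamma_+>\gamma_-$ we label them so that $M^\flat<\sqrt2<M^\sharp$. If $\gamma_+=\gamma_-$ they are $M^\flat=M$ and $M^\sharp=M/\sqrt{M^2-1}$. In both cases $M^\flat\to1$ and $M^\sharp\to\infty$ as $M\to1$.

Let $M_+$ minimize $c_+M+c_-M^\sharp(M)$ over $(1,\infty)$, and put $M_-=M^\sharp(M_+)$. Then $M_->\sqrt2$; for $\gamma_+=\gamma_-$ this follows from $M_+^2=1+(c_-/c_+)^{2/3}<2$. Differentiating at the minimum gives
\begin{equation}\label{crit}
\jump{\gamma\Psi(M)}=0,\qquad
\frac{\gamma_+\Psi'(M_+)}{c_+}+\frac{\gamma_-\Psi'(M_-)}{c_-}=0,\qquad
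\Psi'(M_+)<0<\Psi'(M_-).
\end{equation}
We call this the critical state, and we set $\beta_\pm=\pm\sqrt{M_\pm^2-1}$.

\subsection{Weighted Sobolev spaces and symbols}

For $\sigma\ge1$, the Fourier transform of $e^{-\sigma t}f$ on $\mathbb R\times\mathbb T$ turns $\dt,\dx$ into $\tau,i\xi$, where $\re\tau=\sigma$. Put $\lambda=(|\tau|^2+\xi^2)^{1/2}$, and let $H^s_\sigma$ be the space with norm $|f|_s=\norm{e^{-\sigma t}\lambda^sf}_{L^2}$. For a function $\phi$ on $\{y>0\}$ we write $\norm\phi_s^2=\int_0^\infty|\phi(y)|_s^2\,dy$, and $|\phi|_s$ is the norm of its trace.

We use the usual classes $S^j$ of symbols with parameter $\sigma$, their operators $\Op(\cdot)$, the composition formula and the sharp G\aa rding inequality \cite{BS,hormander}. One observation is used often. If symbols differ from Fourier multipliers by $O(\delta)$, then the remainders in their compositions are $O(\delta)$, since every remainder contains a derivative in $(t,x)$.

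The ordinary norms in all variables, taken over times before $t$, are denoted by $H^s(t)$ and $C^s(t)$. An operator is \emph{causal} if it preserves the property of vanishing before any given time. A bound on $H^s_\sigma$ for a causal operator restricts to the times before any $t$.

\subsection{Main results and plan of paper}

Guo and Tice \cite{GT} studied \eqref{euler}--\eqref{jumps} near a Rayleigh-Taylor equilibrium. They proved that the linearized problem has unique solutions, which depend discontinuously on the data. They deduced that the non-linear problem has no existence theory with Lipschitz estimates in Sobolev spaces; see Ebin \cite{ebin} for the incompressible case. Their work leaves open whether a classical solution of the non-linear problem, when there is one, is determined by its data. We show that in general it is not.

\begin{thm}\label{main}
Assume \eqref{hyp}, and let $g\ge0$ and $p_0>0$. There exist $T>0$ and two solutions of \eqref{euler}--\eqref{jumps}, smooth on $[0,T]$ and irrotational in each fluid, with the following properties.
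\begin{enumerate}
\item They have the same initial data. These depend only on $y$, with $h=0$ and pressure $p_0$ on the interface.
\item The first solution is independent of $x$.
\item For the second solution, $\dx h$ does not vanish identically on $(0,T')\times\mathbb T$ for any $T'>0$.
\end{enumerate}
The horizontal translates of the second solution form a continuum of smooth solutions with the same data.
\end{thm}

If $\gamma_+=\gamma_-=\gamma$, the two fluids are a single ideal gas $p=e^S\rho^\gamma$ whose entropy takes the two values $\log K_\pm$. The conditions \eqref{jumps} are then the Rankine-Hugoniot conditions for a contact discontinuity. This gives the following special case.

\begin{cor}
Let $\gamma>1$. The full Euler equations of an ideal gas, in two or three dimensions and without external force, have initial data with infinitely many piecewise $C^\infty$ solutions. Each solution has one smooth contact discontinuity and no other singularity. Each satisfies the conservation laws for mass, momentum, energy and entropy in the sense of distributions.
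\end{cor}

Non-uniqueness of admissible \emph{weak} solutions is known from convex integration. See \cite{DS,CDK} for the compressible equations, \cite{KS,horimoto} for contact discontinuity data, and \cite{GKS} for the incompressible Rayleigh-Taylor problem. Those solutions oscillate on all scales in an open set. To our knowledge there was no earlier example in the classical class in which the free boundary problem is posed.

In that class, two-dimensional vortex sheets are linearly stable when the slip exceeds a supersonic threshold \cite{miles,CS04}. Strictly above the threshold, Coulombel and Secchi proved local existence \cite{CS08} and uniqueness \cite{CS09} for isentropic flow. Existence for the ideal gas is due to Morando, Trebeschi and Wang \cite{MTW}. Our solutions lie on the threshold at $t=0$, and on its stable side for every $t>0$. Thus uniqueness can be lost when the strict stability condition fails at a single instant. The theorem does not cover a single isentropic gas or two isothermal gases. It also makes no claim about data near a state of rest.

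The mechanism is as follows. Near the critical state, the slope $v=\dx h$ behaves like a solution of
\[
\dt^2v-a(t)\dx^2v=\kappa_*\dx^2(v^2),\qquad\kappa_*\ne0 .
\]
The coefficient $a(t)\ge0$ is set by a planar sound wave contained in the initial data. We make it oscillate on a sequence of intervals $I_n$ that accumulate at $t=0$. On $I_n$, frequencies of size $N_n$ grow by parametric resonance, and much higher frequencies do not grow. The wave produced on the preceding interval $I_{n+1}$ is concentrated on a scale much smaller than $1/N_n$. Its square therefore acts as a point source of one sign, and this source seeds the wave on $I_n$. There is no first interval, so no initial seed is needed. The model equation is only a guide; all our estimates concern the full system.

Parametric resonance on accumulating intervals comes from the work of Colombini, Jannelli and Spagnolo on linear weakly hyperbolic equations \cite{CoSp,CJS}. There the transfer between frequencies is made by a specially chosen potential, whereas here the Euler equations must supply it. For non-uniqueness in specially designed analytic non-linear systems, see M\'etivier \cite{metivier}. Weakly non-linear waves on supersonic vortex sheets were studied by Artola and Majda \cite{AM}. We also use Alinhac's good unknown \cite{alinhac}, cutoffs transported along rays as in \cite{CS04}, a reduction to the interface related to that of \cite{MST}, and high order expansions in the manner of Grenier \cite{grenier}.

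Section 2 constructs the planar solution and fixes the domain. Section 3 proves linear estimates that remain valid down to $t=0$. Section 4 builds the cascade as an approximate solution, and Section 5 corrects it to an exact one.

\section{Formulation in flattened coordinates}

\subsection{Potential flow and the boundary symbol}

We seek $u_\pm=\nabla\Phi_\pm$, with enthalpy $H=-\dt\Phi-|\nabla\Phi|^2/2$. The pressure and the sound speed are functions of $H$, with $dp/dH=\rho$, $d\rho/dH=\rho/c^2$ and $d(c^2)/dH=\gamma-1$. For $g=0$ the problem becomes
\begin{equation}\label{pot}
\begin{cases}
c^{-2}\big(\Phi_{tt}+2\nabla\Phi\cdot\nabla\Phi_t+\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\big)-\Delta\Phi=0&\text{in each fluid},\\
h_t+\dx\Phi_\pm h_x-\dy\Phi_\pm=0,\qquad \jump p=0&\text{on }y=h.
\end{cases}
\end{equation}

Linearize at the critical state, and reflect the lower fluid so that both occupy $\{y>0\}$. The interior operators are
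\[
L^0_\pm=c_\pm^{-2}X_\pm^2-\dx^2-\dy^2,\qquad X_\pm=\dt+U_\pm\dx .
\]
Their decaying solutions are $e^{-\mu^0_\pm y}f_\pm$, where $\mu_\pm^0=(X_\pm^2/c_\pm^2+\xi^2)^{1/2}$. These roots satisfy
\[
\re\mu^0_\pm\ge\sigma/c_\pm,\qquad|\mu_\pm^0-i\beta_\pm\xi|\le C|\tau|.
\]
The three interface conditions act on $(f_+,f_-,h)$ by the matrix
\[
\bb^0(\tau,\xi)=\begin{pmatrix}\mu^0_+&0&X_+\\0&-\mu^0_-&X_-\\-\rho_+X_+&\rho_-X_-&0\end{pmatrix}.
\]
At $\tau=0$ its right and left null vectors are
\[
e=(-U_+/\beta_+,\ U_-/\beta_-,\ 1),\qquad e^*=(\rho_+U_+/\beta_+,\ \rho_-U_-/\beta_-,\ 1).
\]
For $\xi>0$ write $\tau=-iz\xi$, and define $d(z)$ by $i\xi\,d(z)=\sum_\pm\rho_\pm X_\pm^2/\mu^0_\pm$. Then $\det\bb^0=-i\xi\mu^0_+\mu^0_-d(z)$. In the \emph{gap} $U_-+c_-<z<U_+-c_+$ we have
\begin{equation}\label{dgap}
d(z)=p_0\gamma_+\Psi\Big(\frac{U_+-z}{c_+}\Big)-p_0\gamma_-\Psi\Big(\frac{z-U_-}{c_-}\Big).
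\end{equation}

\begin{lem}\label{zeros}
On $\{\re\tau\ge0,\ \lambda\ne0\}$, the only zeros of $\det\bb^0$ are a double zero at $\tau=0$ and a simple zero at $\tau=-iz_1\xi$, where $z_1\ne0$ lies in the gap. Outside any conic neighborhood of these zeros, $(\bb^0)^{-1}=O(\lambda^{-1})$. For $\sigma\ge1$,
\begin{equation}\label{inverse}
(\bb^0)^{-1}=\frac{2i\xi}{d''(0)\tau^2}\,e\otimes e^*+O(1).
\end{equation}
\end{lem}

\begin{proof}
The determinant equals $-\rho_-\mu^0_+X_-^2-\rho_+\mu^0_-X_+^2$. It is nonzero when $\xi=0$, and also when one of $X_\pm,\mu^0_\pm$ vanishes. By conjugation symmetry it remains to study $d$ on $\{\im z\ge0\}$. We have $d=-\sum\rho_\pm c_\pm^2z_\pm^2/\sqrt{z_\pm^2-1}$, where $z_\pm=(z-U_\pm)/c_\pm$ and the root is asymptotic to $z_\pm$. The identity
\[
\frac{z^2}{\sqrt{z^2-1}}=z+\frac1\pi\int_{-1}^1\frac{r^2\,dr}{\sqrt{1-r^2}\,(z-r)}
\]
shows that $d$ is an affine function plus $\int(r-z)^{-1}d\mathfrak m(r)$. Here $\mathfrak m$ is carried by the intervals $|r-U_\pm|<c_\pm$, and its density is positive there except at $U_\pm$. By \eqref{crit}, $d(0)=d'(0)=0$. Hence
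\[
d(z)=z^2\int\frac{d\mathfrak m(r)}{r^2(r-z)}.
\]
The integral has positive imaginary part for $\im z>0$, and also on the two intervals away from $U_\pm$. It is nonzero on the two unbounded parts of the real axis. On the gap its derivative is positive, so it has at most one zero there, and that zero is simple.

The function $c_+M+c_-M^\flat(M)$ takes the value $U_+-U_-$ at some $M>1$. By \eqref{dgap}, $z_1=U_+-c_+M$ is a zero of $d$. It is not $0$, because $M^\flat(M_+)\ne M_-$. So $z_1$ is the zero of the integral, and $d''(0)\ne0$. Finally, $i\xi d$ is the Schur complement of the upper left block of $\bb^0$, and expanding at the zeros gives \eqref{inverse}.
\end{proof}

Two further constants must be nonzero. The first is the derivative $d_p$ of $d(0)$ with respect to $p_0$, with $U_\pm$ held fixed. Since $d\log c/dp=(\gamma-1)/(2\gamma p)$, we find from \eqref{crit} and $\gamma_+>1$ that
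\begin{equation}\label{dp}
d_p=-\jump{\tfrac{\gamma-1}2M\Psi'(M)}>0.
\end{equation}
The second is the jump of Busemann's second order pressure coefficient \cite{LR},
\begin{equation}\label{kappa}
\kappa=\jump{\rho U^2\,\frac{(\gamma+1)M^4-4\beta^2}{4\beta^4}}.
\end{equation}
Using $\Psi'=M(M^2-2)/|\beta|^3$, we can write the quantity in the bracket as
\[
\tfrac12\gamma p_0\Psi\Big(\gamma\Psi-\Big(\frac{\gamma-1}2M+\frac1M\Big)\Psi'\Big).
\]
So \eqref{crit} gives $\kappa>0$.

\subsection{The planar solution}

Choose a smooth, positive, $1$-periodic function $\alpha$, equal to $1$ near the integers, such that Hill's equation
\begin{equation}\label{hill0}
v''+k^2\alpha(\theta)v=0
\end{equation}
is unstable for some $k$. For example, the step function equal to $4$ on $(1/3,2/3)$ and to $1$ elsewhere has monodromy trace $-5/2$ at $k=3\pi/4$, and a slight smoothing of it will do.

Let $\Gamma(k)\ge0$ be the Floquet exponent. It is even, continuous, and smooth where it is positive, and $\Gamma(k)\le C|k|$. For large $|k|$, the Liouville-Green transformation shows that $|v|^2+|v'|^2/(k^2\alpha)$ changes over $j$ periods by a factor of at most $Ce^{Cj/|k|}$. Hence $\Gamma(k)\le C/|k|$, and $\Gamma$ attains its maximum $\Gamma_*>0$ at some $k_*>0$.

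Set
\[
t_n=2^{-n},\quad\omega_n=2^{n^2},\quad N_n=2^{n^5},\quad a_n=(\omega_n/N_n)^2,\quad
\Theta_n=\omega_nt_n/4,\quad E_n=e^{\Gamma_*\Theta_n}.
\]
On $I_n=[t_{n+1},t_n]$ the variable $\theta=\theta_n(t)=\omega_n(t-3t_n/4)$ runs over $[-\Theta_n,\Theta_n]$. Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $n\ge n_0$ and $t\in I_n$, define
\begin{equation}\label{adef}
a(t)=\begin{cases}a_{n+1}+(a_n-a_{n+1})\zeta(\theta+1),&\theta\le0,\\ a_n\alpha(\theta),&\theta\ge0.\end{cases}
\end{equation}
Put $a=0$ for $t\le0$ and $a=a_{n_0}$ for $t\ge t_{n_0}$. Then $a\in C^\infty(\mathbb R)$.

When $n$ is understood we write $N=N_n$. The notation $A\preceq B$ means $|A|\le N^{o(1)}B$ as $n\to\infty$, at a rate that may depend on the number of derivatives involved. Thus $\omega_{n+j}\preceq1$ and $N_{n+j}=N^{1+o(1)}$ for each fixed $j\in\mathbb Z$.

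The planar solution has $h=0$ and $\bar\Phi_\pm=U_\pm x+\bar\phi_\pm(t,y)$. The equation for $\bar\phi_\pm$ is a one-dimensional quasilinear wave equation, so it is also strictly hyperbolic with $y$ as the evolution variable. We solve it in this direction. The Cauchy data on $y=0$ are $\dy\bar\phi_\pm=0$ and the pressure
\begin{equation}\label{pdef}
p(t)=p_0-\frac{d''(0)}{2d_p}\,a(t).
\end{equation}
If $n_0$ is large, the data are nearly constant, and each $\bar\phi_\pm$ exists and is smooth for $|y|\le2$. Finite speed of propagation gives the following bound, for every fixed $C$:
\begin{equation}\label{background}
\begin{gathered}
\text{on }|t|+|y|\le Ct_n,\text{ the difference between }\nabla_{t,x,y}\bar\Phi_\pm\\
\text{and its critical value is }\preceq N^{-2},\text{ and so are all its derivatives.}
\end{gathered}
\end{equation}

\subsection{Linearization in flattened coordinates}

We look for a second solution in the form
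\[
\Phi_\pm(t,x,h\pm y)=\bar\Phi_\pm(t,x,h\pm y)+\phi_\pm(t,x,y),\qquad y\ge0 .
\]
Let $w=(\phi_+,\phi_-,h)$, and let $\cF(w)$ consist of the five left sides of \eqref{pot} in these coordinates. This is a smooth non-linear differential operator of second order, and $\cF(0)=0$. Throughout, $w$ and the sources for its linearized equations are supported in $\{0\le y\le C_0t\}$, where $C_0=2\max c_\pm$. This property is preserved by $\cF$ and, through finite speed of propagation, by the linear solution operators below.

In the equation $\cF'(w)(\dot\phi,\eta)=f$ we pass to the good unknown $\psi_\pm=\dot\phi_\pm\mp\eta\,\dy\phi_\pm$. We normalize the coefficients of the highest normal derivatives, and we use the kinematic conditions to remove $\dy\psi_\pm$ from the pressure condition. With $W=(\psi_+,\psi_-,\eta)|_{y=0}$, the result has the form
\begin{equation}\label{linear}
\begin{cases}
L_\pm\psi_\pm+b_\pm\eta=F_\pm&\text{in }y>0,\\
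\mp\dy\psi_\pm+T_\pm W=G_\pm,\qquad T_0W=G_0&\text{on }y=0.
\end{cases}
\end{equation}
Here $L_\pm-L^0_\pm$ has no $\dy^2$ term, and $T_\pm,T_0$ are first order operators in $(t,x)$. All coefficients are real. They are smooth functions of the planar solution and of the derivatives of $w$ up to order three. At the critical state we recover $L^0_\pm$ and $\bb^0$.

\section{Analysis of the linear problem}

We allow the unknowns in \eqref{linear} to be vectors. The principal parts then act in the same way on each component, while the lower order coefficients may be matrices.

In the first two subsections the coefficients are defined for all $t$, have bounded derivatives, and take their critical values for $y\ge1$. Fix a large integer $k_0$. Let $\delta$ be the $C^{k_0}$ distance of the principal coefficients from their critical values. Let $\delta_s$ be the $C^{k_0+|s|}$ distance of all the coefficients from their critical values, multiplied by a large constant that depends on $s$ and on the number of components. We assume that
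\[
\ep:=\delta+\delta_s/\sigma
\]
is smaller than a fixed constant. The letter $\nu$ denotes a positive exponent, independent of $s$, which we may decrease finitely many times.

\subsection{The Dirichlet-to-Neumann operator}

We consider one fluid and omit the sign. The Dirichlet problem for $L$ has a unique causal solution, and
\begin{equation}\label{dirichlet}
\sigma\norm\phi_{s+1}^2+\sigma\norm{\dy\phi}_s^2+|\dy\phi|_s^2\le C\big(|\phi|_{s+1}^2+\sigma^{-1}\norm{L\phi}_s^2\big).
\end{equation}
This is the standard estimate for a wave equation with timelike boundary \cite[Section 24.1]{hormander}. It follows by using the multiplier $X+c'\dy$, with $|c'|$ small, on $\lambda^s\phi$; the commutators and the lower order terms are absorbed because $\ep$ is small.

Define $\Lambda f=-\dy\phi|_{y=0}$, where $L\phi=0$ and $\phi|_{y=0}=f$. Let $\mu$ be the analogue of $\mu^0$ for the frozen principal part of $L$. Fix a smooth multiplier $\chi(\tau,\xi)$, homogeneous of degree zero, which equals $1$ near the zeros in Lemma \ref{zeros} and is supported in a small conic neighborhood of them. Near the support of $\chi$, the symbol $\mu$ is smooth and $\re\mu\in\sigma S^0$.

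\begin{lem}\label{DN}
\begin{enumerate}
\item[(i)] We have $|(\Lambda-\mu^0)f|_s\le C\ep^\nu|f|_{s+1}$, with $C$ independent of $s$.
\item[(ii)] The operators $\chi\Lambda-\Op(\chi\mu)$ and $\Lambda\chi-\Op(\chi\mu)$ have norm at most $C_s\delta_s$ on $H^s_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=-Z^2+R+BZ+B'$ with $Z=\dy+Z'$. Here $Z'$ is a real tangential vector field of size $O(\delta)$, $R$ is scalar and tangential with quadratic symbol $\mathsf r$, $B$ is a matrix, and $B'$ is tangential of order one. Then $\mu=\sqrt{\mathsf r}+Z'(\tau,i\xi)$. In the weighted inner product, $Z$ is skew-adjoint up to a boundary term and an error $O(\delta\sigma)$.

Let $0<r<1$, let $C_r$ stand for $Cr^{-C}$, and suppose that $C_r\ep$ is small. Put
\[
m=\chi'\sqrt{\mathsf r}+(1-\chi')\sigma,\qquad\mathcal M=\Op(m),
\]
where the multiplier $\chi'$ is $1$ for $|\mu^0|\ge r\lambda/4$ and $0$ for $|\mu^0|\le r\lambda/8$. If $m^0$ is the value of $m$ at the critical state, then $m-m^0\in C_r\delta S^1$. Moreover $\re m\ge(1-C_r\delta)\re m^0$. This is clear where $\re\mathsf r\ge0$. Elsewhere it follows from $\re\sqrt{\mathsf r}=\im\mathsf r/(2\im\sqrt{\mathsf r})$, since the perturbation of $\im\mathsf r$ is $O(\delta\sigma\lambda)$. The sharp G\aa rding inequality, applied to $m-(1-C_r\delta)m^0$, now gives
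\begin{equation}\label{garding}
\re\mathcal M\ge\sigma/C.
\end{equation}

To prove (i), let $|f|_{s+1}=1$. Split $\lambda^s\phi$ by multipliers into two parts, with spectra in $\{|\mu^0|\le r\lambda\}$ and $\{|\mu^0|\ge r\lambda/2\}$. By \eqref{dirichlet}, each part $\psi$ satisfies
\[
\sigma^{1/2}(\norm\psi_1+\norm{Z\psi}_0)+|\psi|_1+|Z\psi|_0\le C,\qquad
\norm{Z^2\psi-R\psi}_0\le C_r\ep\sigma^{1/2}.
\]
On the spectrum of the first part, $\sigma\le Cr\lambda$. Pairing its equation with $\psi$ gives $\sigma\norm{Z\psi}_0^2\le Cr+C_r\ep$. We next pair it with $Z\psi$ and use $|\im(\mu^0)^2|\le C\sigma\lambda$. This gives
\[
|Z\psi|_0^2\le Cr^2+C\sigma\norm\psi_1\norm{Z\psi}_0+C_r\ep\le(Cr+C_r\ep)^{1/2}.
\]
Also $|\mu^0\psi|_0\le Cr$. For the second part, $v=(Z+\mathcal M)\psi$ satisfies $\norm{(Z-\mathcal M)v}_0\le C_r\ep\sigma^{1/2}$. Pairing with $v$ and using \eqref{garding} gives $|v|_0\le C_r\ep$. Taking $r$ to be a small power of $\ep$ proves (i).

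To prove (ii), fix $r$ so that $\chi'=1$ near the support of $\chi$, and let $|f|_s=1$. For $\mathcal M_1=\Op(m+m_0)$ we have
\[
L+(Z-\mathcal M_1-B)(Z+\mathcal M_1)=R+B'+[Z,\mathcal M_1]-(\mathcal M_1+B)\mathcal M_1=:\mathcal S .
\]
Near the support of $\chi$, the second order symbol of $\mathcal S$ vanishes. Its first order symbol is $-2mm_0$ plus a known symbol in $\delta_sS^1$. We choose $m_0\in\delta_sS^0$, vanishing for $y\ge1$, to cancel it there. What remains on that set has order zero and size $O(\delta_s+\delta_s^2)=O(\delta_s\sigma)$.

For $0\le y\le1$, transport $\chi$ by the Hamilton flow of $\im(m-Z')$, starting from $y=0$. Let $\mathcal K(y)$ be the operator with the resulting symbol. This symbol is $\chi+O(\delta_s)$ in $S^0$, and its support is within an angle $O(\delta)$ of that of $\chi$. Since $\re(m-Z')\in\sigma S^0$ there, the commutator $[Z-\mathcal M_1-B,\mathcal K]$ has order $-1$ and size $O(\delta_s\sigma)$. So $v=(Z+\mathcal M_1)\phi$ satisfies
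\[
\norm{(Z-\mathcal M_1-B)\mathcal Kv}_s\le C_s\delta_s\sigma\big(\norm\phi_s+\norm v_{s-1}\big)\le C_s\delta_s\sigma^{1/2}
\]
on $0<y<1$. At $y=1$ we have $v=(m^0-\mu^0)\phi$, and hence $\mathcal Kv=0$. The energy estimate in $y$, with \eqref{garding}, gives $|\chi v|_s\le C_s\delta_s$. This is the bound for $\chi\Lambda$.

Finally, take the transpose of $\Lambda$ and reflect $(t,x)\mapsto(-t,-x)$. By Green's formula, the result is the Dirichlet-to-Neumann operator of an operator of the same kind, up to multiplication by a function of size $O(\delta_s)$. This operation fixes $L^0$ and $\chi$. So the bound for $\chi\Lambda$ on $H_\sigma^{-s}$ gives the bound for $\Lambda\chi$ on $H_\sigma^s$.
\end{proof}

\subsection{Reduction to the interface}

Solving the two Dirichlet problems reduces \eqref{linear} to
\begin{equation}\label{reduced}
\BB W=\tilde G,\qquad\tilde G=(G_++\dy\psi^F_+,\ G_--\dy\psi^F_-,\ G_0)|_{y=0}.
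\end{equation}
Here $L_\pm\psi_\pm^F=F_\pm$ with zero boundary values. The operator $\BB$ is causal, and its principal symbol $\bb$ is formed from $\mu_\pm$, $T_\pm$ and $T_0$.

Near the zeros of $\det\bb^0$, the function $(i\xi)^{-3}\det\bb(-iz\xi,\xi)$ is analytic in $z$ and real for real $z$. By the Weierstrass preparation theorem, its zeros are those of $(z-z_1)((z-z_0)^2-\tilde a)$. Here $z_0,z_1,\tilde a$ are real, smooth functions of the frozen principal coefficients. For the planar solution, \eqref{pdef} gives $\tilde a=a+O(a^2)$. We define
\[
\cP=(\dt+z_1\dx)\big((\dt+z_0\dx)^2-\tilde a\dx^2\big).
\]
The next lemma compares $\BB$ with this scalar operator. It is important that the error carries the factor $\delta_s$.

\begin{lem}\label{param}
\begin{enumerate}
\item[(i)] For $\vartheta=\vartheta(t)$ we have $|[\BB,\vartheta]W|_2\le C\norm\vartheta_{C^{k_0}}(|\cP W|_0+|W|_2)$, where $C$ depends on a bound for $\delta_2$.
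\item[(ii)] Let $s_0\ge5$. Suppose that for all $\sigma\ge\sigma_0$ and $0\le s\le s_0$, $\ep$ is small and $\cP$ has an inverse $H^s_\sigma\to H^{s+2}_\sigma$ of norm at most $\Upsilon$. If $\delta_{s_0}\Upsilon$ is small enough, then $\BB$ has a causal inverse, bounded on $H^s_\sigma$ for $2\le s\le s_0$, and
\[
|\cP W|_0+|W|_2\le C(1+\Upsilon)|\BB W|_2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Cut off $\mu_\pm$ in $\bb$ on the set where $|\mu^0_\pm|\le r\lambda$, with $r$ small and fixed. Then $\bb\in S^1$, and $\bb$ is elliptic on the support of $1-\chi$, uniformly in $r$. Let $\mathbf c\in S^2$ be the product of $\bb^{-1}$ and the principal symbol of $\cP$.

By Lemma \ref{DN}, the operator $\mathbf E=\BB-\Op(\bb)$ has small norm from $H^{s+1}_\sigma$ to $H^s_\sigma$, and $\mathbf E\chi=O(\delta_s)$ on $H^s_\sigma$. The terms $b_\pm\eta$ contribute $O(\delta_s)$ on $H^s_\sigma$, by \eqref{dirichlet}. Since $\cP$ is elliptic on the support of $1-\chi$, we get $|\mathbf EW|_2\le C(|\cP W|_0+|W|_2)$. Applying this to $W$ and to $\vartheta W$ proves (i), because $[\Op(\bb),\vartheta]$ has order zero.

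The operator $\mathbf E'=\mathbf E\Op((1-\chi)\bb^{-1})$ has norm at most $1/2$ on $H^s_\sigma$, and $\BB=(1+\mathbf E')\Op(\bb)+O(\delta_s)$ on that space. Therefore
\[
\Op(\mathbf c)(1+\mathbf E')^{-1}\BB=\cP+O(\delta_s),\qquad
\BB\Op(\mathbf c)=(1+\mathbf E')\cP+O(\delta_s),
\]
where the errors have order two. The first identity gives the estimate in (ii). The second gives a right inverse, by a Neumann series.

It remains to prove causality. The family $e^{-\sigma t}\BB e^{\sigma t}$ is holomorphic in complex $\sigma$. By the resolvent identity its inverse is holomorphic too, with a loss of two derivatives. So for $G\in C_c^\infty$, the solution found in $H^s_\sigma$ is holomorphic in $\sigma$. It does not depend on $\im\sigma$, and hence it does not depend on $\sigma$. Letting $\sigma\to\infty$ in the estimate shows that it vanishes before $G$ is switched on.
\end{proof}

\subsection{Estimates down to the initial time}

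Put $\omega(t)=\omega_n$ on $I_n$, $\cG(t)=\int_t^1\omega$, and $N(t)=2^{|\log_2t|^5}$. Note that $\log N(t)=o(\cG(t))$ as $t\to0$. For a small $T$ of the form $t_n$, define
\[
[w]_{s,j}=\sup_{0<t\le T}e^{Q\cG(t)}N(t)^j\norm w_{H^s(t)},\qquad\norm w_{(s)}=[w]_{s,0}+[w]_{0,s}.
\]
Interpolation gives $[w]_{s,j}\le C\norm w_{(s+j)}$. Let $\mathcal X$ be the space on which all these norms are finite.

\begin{prop}\label{tame}
There are $Q\ge\Gamma_*$ and $l\in\mathbb N$ such that the following holds for small $T$. Let $w$ be smooth, with $\norm w_{C^l(t)}\le N(t)^{-4}$ for $0<t\le T$. Then for every $f\in\mathcal X$ the equation $\cF'(w)\dot w=f$ has a solution in $\mathcal X$, and for all $s\ge0$
\[
\norm{\dot w}_{(s)}\le C_s\big(\norm f_{(s+l)}+\norm w_{H^{s+l}(T)}\norm f_{(l)}\big).
\]
\end{prop}

\begin{proof}
It suffices to treat \eqref{linear}. We may assume that $f=0$ near $t=0$, since such functions are dense in $\mathcal X$. Extend $w$ slightly beyond $T$.

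\emph{Step 1: one interval.} Let $t'=t_{n+1}-2/\omega_{n+1}$. We modify the coefficients outside the region $t'\le t\le t_n$, $y\le C_0t_n$. To do so, we cut off their perturbation in $y$, and we compose them with a nondecreasing function of $t$ with values in $[t'-1/\omega_{n+1},t_n+1/\omega_n]$. By \eqref{background}, $\delta_5\preceq N^{-2}$ if $l$ is large. By \eqref{adef} and the hypothesis on $w$, we have $1/\tilde a\preceq N^2$, $\tilde a>0$, and
\[
\int_{t''}^t\sup_x|\nabla_{t,x}\log\tilde a|\le C\omega_n(t-t'')+o(\log N)\qquad(t''<t).
\]

Put $Y_i=\dt+z_i\dx$ and $\Box=Y_0^2-\tilde a\dx^2$. Then $\cP=Y_1\Box$, and $\cP-\Box Y_1$ has order two and coefficients $O(\delta)$. So the energy
\[
\mathsf e^2=\int_{\mathbb T}|Y_0Y_1W|^2+\tilde a|\dx Y_1W|^2+|\Box W|^2\,dx
\]
satisfies
\[
\mathsf e'\le C\big(1+\sup_x|\nabla\log\tilde a|\big)\mathsf e+C\norm{\cP W}_{L^2_x}+C\delta\sum_{j\le2}\norm{\nabla_{t,x}^jW}_{L^2_x}.
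\]
The principal parts of $Y_0Y_1$, $\dx Y_1$ and $\Box$ span all second order derivatives. Hence, for $\sigma\ge\sigma_n:=C_1\omega_n$, Gronwall's inequality gives
\[
\sigma|W|_2\preceq N\big(|\cP W|_0+\delta|W|_2\big).
\]
The last term is absorbed, since $N\delta\preceq N^{-1}$. The commutators with up to five derivatives are absorbed in the same way. Thus Lemma \ref{param}(ii) applies with $\Upsilon\preceq N$, and for large $n$
\begin{equation}\label{onestep}
|\cP W|_0+|W|_2\le N^2|\BB W|_2\qquad(\sigma=\sigma_n).
\end{equation}
The constant $C_1$ does not depend on the number of components. For the finitely many remaining $n$ we use a larger $\sigma$, which only affects constants. For fixed $n$ we have $\Upsilon=O(1/\sigma)$ for every $s_0$, so smooth data have smooth solutions.

\emph{Step 2: successive intervals.} The last argument applies on any time interval that stays away from $0$. So \eqref{reduced} has a smooth solution $W$ that vanishes near $t=0$. Put
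\[
\mathsf x(t)=\norm W_{H^2(t)}+\norm{\cP W}_{H^0(t)}.
\]
Let $\vartheta$ rise from $0$ to $1$ on the first half of $[t',t_{n+1}]$, and let $\vartheta_1$ fall from $1$ to $0$ on the second half. By causality,
\[
\BB(\vartheta W)=\vartheta\tilde G+[\BB,\vartheta]\vartheta_1W .
\]
We apply Lemma \ref{param}(i) with a fixed $\sigma$, leaving the coefficients unmodified at earlier times. It shows that the last term is $\preceq\mathsf x(t_{n+1})$ in $H^2(t_n)$. Then \eqref{onestep} and \eqref{dirichlet} give, for $t\in I_n$,
\[
\mathsf x(t)\le CN^3\Big(e^{\sigma_n(t-t_{n+1})}\mathsf x(t_{n+1})+\sup_{t_{n+1}\le t''\le t}e^{\sigma_n(t-t'')}\norm f_{H^2(t'')}\Big).
\]
Take $Q\ge2C_1$ and multiply by $e^{Q\cG(t)}N(t)^j$. At $t=t_n$, the weighted value of $\mathsf x(t_{n+1})$ appears with a factor of at most $CN^3e^{-\sigma_n|I_n|}$, which tends to zero. We can therefore iterate over the endpoints $t_n$, and then use the inequality once more for intermediate times. With \eqref{dirichlet}, this gives
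\begin{equation}\label{base}
[\psi,\eta]_{1,j}\le C_j[f]_{2,j+6}\qquad(j\ge0).
\end{equation}

\emph{Step 3: higher derivatives.} Apply \eqref{base} to the system for all tangential derivatives of $\mathsf u=(\psi,\eta)$ of order at most $s$. Commutator terms with at most ten derivatives on a coefficient are lower order terms of this system. We treat the other terms as sources. By interpolation, their $H^2(t)$ norm is at most
\[
C_s\big(\norm{\mathsf u}_{H^{s-6}(t)}+\norm w_{C^{s+7}(T)}\norm{\mathsf u}_{H^0(t)}\big),
\]
and they are absent if $s\le10$. Normal derivatives are recovered from the interior equations. We obtain
\[
\norm{\mathsf u}_{(s+1)}\le C_s\big(\norm f_{(s+9)}+\norm{\mathsf u}_{(s)}+\norm w_{C^{s+7}(T)}\norm f_{(14)}\big).
\]
Induction on $s$ and the relation between $\psi$ and $\dot\phi$ finish the proof.
\end{proof}

\section{Construction of a growing solution}

In this section we linearize at the planar solution, so the horizontal Fourier modes decouple. We write $\hat f(\xi)$ for Fourier coefficients in $x$. The index $n$ is large, the frequencies satisfy $|\xi|\le nN_{n+1}$, and we consider functions on $t\le t_{n-1}$ that vanish for $t\le t_{n+2}$. We cut off the perturbation of the coefficients outside $|t|+y\le Ct_n$. Then Lemma \ref{DN} applies with $\sigma=1$ and $\delta_s\preceq N^{-2}$, for each fixed $s$.

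\subsection{Reduction to Hill's equation}

\begin{lem}\label{volterra}
There is a constant projection $\Pi=e\otimes\tilde e$ such that $\BB W=G$ is equivalent to
\begin{equation}\label{volt}
W+\xi^2\dt^{-2}(a\Pi W)=\cR W+(\bb^0)^{-1}G .
\end{equation}
The operator $\cR$ is causal, and its norm on each $H^s(t)$ is $\preceq N^{-\nu}$.
\end{lem}

\begin{proof}
Let $\BB'=\BB-\bb^0$. Lemmas \ref{zeros} and \ref{DN}(i) give $(\bb^0)^{-1}(1-\chi)\BB'\preceq N^{-\nu}$.

The symbol $\bb$ is $\bb^0$ with $p_0$ replaced by $p(t)$. Let $i\xi\bb'$ be the derivative of $\bb^0(0,\xi)$ with respect to $p_0$, so that $e^*\bb'e=d_p$. Lemma \ref{DN}(ii) and a Taylor expansion in $\tau$ and $p-p_0$ give
\[
\chi\BB'=\chi\,i\xi\,(p(t)-p_0)\bb'+\dt\cR_1,\qquad\norm{\cR_1}\preceq N^{-2}.
\]
We multiply by $(\bb^0)^{-1}$. We use \eqref{inverse}, \eqref{pdef}, and the bounds $|\tau(\bb^0)^{-1}|\le C(1+|\xi|)$ and $|(1-\chi)\xi^2/\tau^2|\le C$. The result is $\xi^2\dt^{-2}a\Pi$, with $\tilde e=e^*\bb'/d_p$, plus an operator of norm $\preceq N^{-1}$. The total remainder $\cR=\xi^2\dt^{-2}a\Pi-(\bb^0)^{-1}\BB'$ is causal, so its bound restricts to $H^s(t)$.
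\end{proof}

Let $\mathcal H$ be the causal solution operator of
\begin{equation}\label{hill}
v''+a(t)\xi^2v=q .
\end{equation}
Put $\Gamma_\xi(t)=\omega_j\Gamma(\xi/N_j)$ on the part of $I_j$ where $\theta_j\ge0$, and $\Gamma_\xi=0$ elsewhere. In our range of $t$ and $\xi$, the propagator of \eqref{hill} is $\preceq\exp\int\Gamma_\xi$. To see this, note that $a\xi^2\preceq1$. Where $a$ is monotone, use the energy $|v'|^2+(1+a\xi^2)|v|^2$. Where $a$ is periodic, use the bound $\norm{\mathsf M^j}\le Cj\norm{\mathsf M}e^{j\Gamma}$ for the monodromy matrix $\mathsf M\in SL_2(\mathbb R)$.

The left side of \eqref{volt} has the inverse $\mathcal T=1-\xi^2\mathcal Ha\Pi$. Let $\wt(t)>0$ be any weight with $(\log\wt)'\ge\Gamma_\xi$. Then $\mathcal T\preceq1$ in the norm $\sup_t\norm\cdot_{H^s(t)}/\wt(t)$. So \eqref{volt} is solved by a Neumann series in $\mathcal T\cR$. With \eqref{dirichlet}, this shows that a mode of $\cF'(0)w=f$ satisfies
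\begin{equation}\label{upper}
\sup_t\norm w_{H^s(t)}/\wt(t)\le N^{C_s}\sup_t\norm f_{H^s(t)}/\wt(t).
\end{equation}

\subsection{Growing modes}

Define the resonant band
\[
\cB_n=\{\xi\in\mathbb Z:\Gamma(\xi/N_n)\ge\Gamma_*/2\}.
\]
Its elements are comparable to $N_n$ in size. Where $\Gamma(k)>0$, choose real growing and decaying Floquet solutions of \eqref{hill0}, smooth and even in $k$, with Wronskian $1$. For $\xi\in\cB_n$ and $k=\xi/N_n$, these give homogeneous solutions of \eqref{hill} on $0\le\theta_n\le\Theta_n$, which we continue to all times.

Let $v^-_\xi$ be the decaying solution, and let $v^+_\xi$ be the growing solution multiplied by $\zeta(\theta_n)$. Then $q_\xi=(\dt^2+a\xi^2)v_\xi^+$ is supported in $0\le\theta_n\le1$. Let $w_\xi e^{i\xi x}$ solve the linearized problem whose only source is
\[
G_0=\frac{d''(0)}{2i\xi}\,q_\xi e^{i\xi x},
\]
and let $W_\xi$ be the trace of $w_\xi$. This source only serves to define the mode, and it will not appear in the final solution. By \eqref{inverse}, the last term of \eqref{volt} is then $e\,\dt^{-2}q_\xi+f_\xi$, where $f_\xi$ and all its time derivatives are $\preceq N^{-1}$.

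To compute the interaction of these modes, we need to know that they vary slowly in time and along Mach lines. For a mode $f(t,y)$, write $f\in\Sl(b)$ if $\sup|\dt^jf|\preceq b$ for every $j$. Put $D=\dy+i\beta\xi$. Write $f\in\Out(b)$ if $\dy^iD^jf\in\Sl(N^ib)$ for all $i$ and for $j\le2$. Since $D$ comes from the derivation $\dy+\beta\dx$, a product of modes in $\Out(b)$ and $\Out(b')$ lies in $\Out(bb')$.

\begin{lem}\label{slow}
For $\xi\in\cB_n$ we have $W_\xi-e\,v^+_\xi\in\Sl(N^{-\nu}E_n)$.
\end{lem}

\begin{proof}
Use the weight $\wt=\exp\int_{t_{n+1}}^t\Gamma_\xi$. It is at most $CE_n$, because $\Theta_{n-1}\Gamma(\xi/N_{n-1})\to0$. The first term of the Neumann series is $ev_\xi^++\mathcal Tf_\xi$, and $\mathcal Tf_\xi\in\Sl(N^{-1}E_n)$.

The term containing $(\mathcal T\cR)^j$ is $\preceq N^{-\nu j}\wt$ in $H^0(t)$. Each of its time derivatives is $\preceq N^{2j}\wt$. Indeed, $(\bb^0)^{-1}$ costs a factor $\preceq N$, and so does $\BB$, by \eqref{dirichlet} applied to the system of time derivatives. The exponent $2j$ does not depend on the order of the derivative. Interpolation therefore puts this term in $\Sl(N^{-\nu j}E_n)$. Finally, the tail of the series from index $j$ on is $\preceq N^{s-\nu j}E_n$ in $H^s$, and we take $j$ large for each $s$.
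\end{proof}

\begin{lem}\label{outgoing}
Let $|\xi|\ge N/n$, and let $L\phi=F$ in one of the fluids.
\begin{enumerate}
\item[(i)] If $F=0$ and $\phi|_{y=0}\in\Sl(1)$, then $\phi\in\Out(1)$.
\item[(ii)] If $F\in\Out(N)$ and $\phi|_{y=0}=0$, then $\dy\phi-F/(2i\beta\xi)\in\Sl(N^{-1})$ at $y=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $L=L^0-V$ and $I[F](y)=\int_y^\infty e^{-\mu^0(y'-y)}F(y')\,dy'$. Then $v=(\dy+\mu^0)\phi$ satisfies
\[
v=I[F+V\phi],\qquad\dy v=\mu^0v-F-V\phi .
\]
An integration by parts gives
\begin{equation}\label{parts}
2i\beta\xi\,I[F]=F+I[DF]-(\mu^0-i\beta\xi)I[F].
\end{equation}
The causal operators $I$ and $\mu^0-i\beta\xi$ preserve the classes $\Sl(b)$.

In both cases, \eqref{dirichlet} shows that all time derivatives of $\phi$ and of $\dy\phi/N$ are $\preceq1$ in $L^2$. The coefficients of $V$ are $\preceq N^{-2}$, and $V$ contains no $\dy^2$. Hence $I[V\phi]\in\Sl(1)$. By \eqref{parts}, $I[F]$ and $I[DF]$ also lie in $\Sl(1)$. Thus $v\in\Sl(1)$, and integrating from $y=0$ gives $\phi,D\phi\in\Sl(1)$. The equation for $\dy v$ gives $\dy D\phi\in\Sl(N)$.

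It follows that $V\phi$ and $DV\phi$ lie in $\Sl(1)$. Now \eqref{parts} improves the bound on $I[V\phi]$ to $\Sl(N^{-1})$. Together with \eqref{parts} for $F$, this proves (ii). In case (i) we have found $v\in\Sl(N^{-1})$. Differentiating the equation for $\dy v$ gives $\dy^iv\in\Sl(N^{i-1})$ for all $i$, and this implies (i).
\end{proof}

\subsection{Fourier synthesis and the transfer to lower frequencies}

An \emph{amplitude} on $\cB_n$ is a function $A:\cB_n\to\mathbb C$ with $A(-\xi)=\overline{A(\xi)}$. We write $|A|=\max|A(\xi)|$ and define the real functions
\[
w_1[A]=\sum_{\xi\in\cB_n}\frac{A(\xi)}{i\xi}\,w_\xi e^{i\xi x},\qquad
v[A]=\sum_{\xi\in\cB_n}A(\xi)\,v_\xi^+e^{i\xi x}.
\]
By Lemma \ref{slow}, $v[A]$ approximates the slope of the interface of $w_1[A]$. For $j\ge2$, define $w_j[A]$ recursively by requiring that the terms of degree $j$ in $A$ cancel in the Taylor expansion of $\cF(\sum_iw_i[A])$. Each $w_j[A]$ is the causal solution of a linear problem for $\cF'(0)$.

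The next lemma says that the second order response to one wave is essentially the next wave. We write $\theta_+=\max(\theta_n,0)$.

\begin{lem}\label{transfer}
There is a homogeneous quadratic map $\cQ_n$ from amplitudes on $\cB_{n+1}$ to amplitudes on $\cB_n$ with the following properties. If $\epsilon=E_{n+1}|A|$ and $v=v[A]$, then
\begin{equation}\label{Qformula}
\cQ_nA(\xi)=\frac{2\kappa\xi^2}{d''(0)\,\omega_n}\int_0^{t_n}v_\xi^-(t)\,\widehat{v^2}(t,\xi)\,dt+O(N^{3-\nu}\epsilon^2).
\end{equation}
Moreover, for $t\le t_n$,
\begin{equation}\label{Qerror}
\norm{w_2[A]-w_1[\cQ_nA]}_{H^s(t)}\le N^{C_s}\epsilon^2e^{\Gamma_*\theta_+/2}.
\end{equation}
\end{lem}

\begin{proof}
Write $w_1[A]=(\phi_+,\phi_-,h)$. Its norms are at most $N^{C_s}|A|\exp(\Gamma_*(\theta_{n+1})_+)$ up to time $t_{n+1}$, and at most $N^{C_s}\epsilon$ on $I_n$. So the modes of $w_2[A]$ outside $\cB_n$ satisfy \eqref{Qerror}, by \eqref{upper}. It remains to treat $\xi\in\cB_n$. We take $\xi>0$ and obtain the other modes by conjugation.

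\emph{The source.} Subtract $\pm h\,\dy\phi_\pm$ from the interior components of $w_2[A]$; these terms satisfy \eqref{Qerror}. What remains solves \eqref{linear}, with sources obtained by expanding \eqref{pot} in the original coordinates about $y=0$. By Lemmas \ref{slow} and \ref{outgoing}, the modes of $\phi_\pm$ lie in $\Out(\epsilon/N)$. Summing over pairs of modes gives $\hat F_\pm(\xi)\in\Out(N^2\epsilon^2)$. Hence the mode $\xi$ of $\tilde G$ lies in $\Sl(N\epsilon^2)$.

We compute $\tilde G$ modulo $\Sl(N^{1-\nu}\epsilon^2)$. At this precision we may discard time derivatives and replace the coefficients by their critical values. In the upper fluid we may also set $\dy\phi=-\beta\dx\phi$, and at $y=0$ we may set $h_x=v$ and $\phi_x=-Uv/\beta$. The interior source is then
\[
F=-\frac U{c^2}\Big(\big(2+(\gamma-1)M^2\big)\phi_x\phi_{xx}+2\phi_y\phi_{xy}\Big)=-\frac{(\gamma+1)M^4}{2U}\,\dx(\phi_x^2).
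\]
Lemma \ref{outgoing}(ii) and the kinematic condition give
\[
\tilde G_+=-\frac{(\gamma+1)M^4}{4\beta U}\phi_x^2-\phi_xh_x+h\phi_{yy}.
\]
The upper fluid contributes
\[
\rho Uh\phi_{xy}+\tfrac12\rho\big(|\nabla\phi|^2-M^2\phi_x^2\big)=\rho Uh\phi_{xy}
\]
to $\tilde G_0$. In $e^*\cdot\tilde G$ the terms $h\phi_{yy}$ and $h\phi_{xy}$ cancel, which leaves
\[
-\rho U^2\,\frac{(\gamma+1)M^4-4\beta^2}{4\beta^4}\,v^2 .
\]
A half turn preserves slopes, so the lower fluid contributes the same expression with the opposite sign. Thus $e^*\cdot\tilde G=-\kappa v^2$ at this precision.

Multiply the mode under study by $i\xi$, and call its trace $W$. By \eqref{inverse}, $W$ solves \eqref{volt} with last term $e\,\dt^{-2}q+f$, where
\[
q=\frac{2\kappa\xi^2}{d''(0)}\,\widehat{v^2}(\xi)\in\Sl(N^3\epsilon^2),\qquad f\in\Sl(N^{3-\nu}\epsilon^2).
\]

\emph{The growing part.} Put $\mathsf j(q)=\omega_n^{-1}\int_0^{t_n}v_\xi^-q\,dt$ and $\mathcal H^\flat q=\mathcal Hq-\mathsf j(q)v_\xi^+$. In the variation of constants formula for $\mathcal H^\flat$, the growing solution is integrated backward from $t_n$ and the decaying one forward. Hence $\mathsf j$ and $\mathcal H^\flat$ have norm $\preceq1$ on the unweighted spaces $H^s(t_n)$.

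Consider the following linear system for a function $V$ and a number $A'$:
\begin{gather*}
A'=\mathsf j(q-\xi^2a\,\tilde e\cdot f'),\qquad V=f'+e\,\mathcal H^\flat(q-\xi^2a\,\tilde e\cdot f'),\\
\text{where }f'=f-A'f_\xi+\cR V.
\end{gather*}
Since $f_\xi\preceq N^{-1}$ and $\cR\preceq N^{-\nu}$, it is solved by contraction. The solution satisfies $A'-\mathsf j(q)\preceq N^{3-\nu}\epsilon^2$ and $\norm V_{H^s(t_n)}\le N^{C_s}\epsilon^2$. The system implies that $V+A'W_\xi$ solves the same equation \eqref{volt} as $W$, so the two are equal. We set $\cQ_nA(\xi)=A'$. The interior part of \eqref{Qerror} follows from \eqref{dirichlet}.
\end{proof}

We must now exclude cancellation in \eqref{Qformula}. Let $\mathcal C_n$ be the cone of nonzero amplitudes on $\cB_n$ such that
\begin{align}
|A(\xi)|&\ge\omega_n^{-2}|A|&&\text{if }|\xi/N_n-k_*|\le\omega_n^{-2},\label{cone1}\\
|A(\xi)-A(\tilde\xi)|&\le2^{-n^4}|A|&&\text{if }\xi,\tilde\xi\in\cB_n\text{ and }|\xi-\tilde\xi|\le nN_{n-1}.\label{cone2}
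\end{align}
The first condition says that the fastest modes are present. The second says that the wave is concentrated near $x=0$.

\begin{lem}\label{cone}
If $n$ is large and $A\in\mathcal C_{n+1}$, then $\cQ_nA\in\mathcal C_n$ and $\epsilon^2\le|\cQ_nA|\le N^4\epsilon^2$.
\end{lem}

\begin{proof}
In this proof $P$ denotes a quantity bounded by a fixed power of $\omega_{n+1}$, so that $\log P=O(n^2)$. We write $\theta=\theta_n$.

For $\xi'\in\cB_{n+1}$ consider the energy $|v|^2+|v'|^2/(a\xi'^2)$ of a homogeneous solution of \eqref{hill} on $I_n$. It is constant for $\theta\le-1$ and nonincreasing for $-1\le\theta\le0$. After that it changes by a bounded factor, since $|\xi'|/N_n\gg\Theta_n$.

Let $\mathcal E$ be the sum of these energies over the modes of $v=v[A]$ at time $t_{n+1}$. By \eqref{cone1},
\[
N_{n+1}\epsilon^2/P\le\mathcal E\le CN_{n+1}\epsilon^2 .
\]
Put $\varsigma(t)=\widehat{v^2}(t,0)\ge0$ and $t_n^*=5t_n/8$. Each mode makes many oscillations in $[t_{n+1},t_n^*]$. Therefore
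\begin{equation}\label{mass}
|\widehat{v^2}(t,\xi)|\le\varsigma(t)\le C\mathcal E\quad(t\le t_n),\qquad
\int_{t_{n+1}}^{t_n^*}\varsigma\,dt\ge t_n\mathcal E/C .
\end{equation}

Let $\bar a(t)=\max_{[0,t]}a$. We have $|\partial_{\xi'}v^+_{\xi'}|\le CE_{n+1}\bar a^{1/2}$ for $t\le t_n$. On $I_{n+1}$ this follows from the Floquet form. On $I_n$ it follows by differentiating \eqref{hill} in $\xi'$ and using the energy above. The modes within distance $nN_n$ of an edge of $\cB_{n+1}$ satisfy $|v^+_{\xi'}|\le E_{n+1}^{2/3}$, so they are negligible. Combining these facts with \eqref{cone2} in the convolution for $\widehat{v^2}$, we get
\begin{equation}\label{coherent}
|\widehat{v^2}(t,\xi)-\widehat{v^2}(t,\tilde\xi)|\le P\mathcal E\big(2^{-(n+1)^4}+|\xi-\tilde\xi|\,\bar a(t)^{1/2}\big)
\quad\text{if }|\xi-\tilde\xi|\le nN_n .
\end{equation}
For $\theta\le-1$ we have $\bar a^{1/2}\le P/N_{n+1}$. Taking $\tilde\xi=0$, we find
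\begin{equation}\label{positive}
\widehat{v^2}(t,\xi)=\varsigma(t)+O(2^{-n^4}\mathcal E)\qquad\text{for }\xi\in\cB_n,\ \theta\le-1 .
\end{equation}

Next consider $v^-_\xi$, for $\xi\in\cB_n$ and $t_{n+2}\le t\le t_n$. It decays exponentially for $\theta\ge0$. For $\theta\le-1$ we have $a\xi^2\le2^{-n^4}$, so it is affine there up to a negligible error. Hence
\[
|v_\xi^-|+N_n|\partial_\xi v^-_\xi|\le C\omega_n .
\]
Suppose that $|\xi/N_n-k_*|\le\omega_n^{-2}$. On $-1\le\theta\le0$, the equation for $v_\xi^-$ is within $O(\omega_n^{-2})$ of the fixed equation $v''+k_*^2\zeta(\theta+1)v=0$. It follows that $v_\xi^-=b_0+b_1\theta+o(1)$ uniformly for $-2\Theta_n\le\theta\le-1$, where $(b_0,b_1)\ne0$ is independent of $n$. So there is a fixed $\theta_*\ge1$ such that $v_\xi^-$ has one sign and is bounded away from zero for $\theta\le-\theta_*$.

Let $J(\xi)$ be the integral in \eqref{Qformula}. By \eqref{mass}, $|J|\le C\omega_n\mathcal E$ on $\cB_n$, and the times with $\theta\ge-\theta_*$ contribute $O(\mathcal E/\omega_n)$. By \eqref{mass} and \eqref{positive},
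\[
|J(\xi)|\ge t_n\mathcal E/C\qquad\text{if }|\xi/N_n-k_*|\le\omega_n^{-2}.
\]
For $|\xi-\tilde\xi|\le nN_{n-1}$, \eqref{coherent} gives
\[
|J(\xi)-J(\tilde\xi)|\le P\mathcal E\big(2^{-(n+1)^4}+N_{n-1}/N_n\big)=o(2^{-n^4}t_n\mathcal E).
\]
The variation of the factor $\xi^2$ in \eqref{Qformula} is negligible at this scale. So is the error term, because $\kappa\ne0$ and $N^{-\nu}=2^{-\nu n^5}$. This proves \eqref{cone1} and \eqref{cone2} for $\cQ_nA$. It also shows that $|\cQ_nA|=N^{3+o(1)}\epsilon^2$.
\end{proof}

\subsection{The cascade}

We can now join the waves into an approximate solution that starts from zero.

\begin{prop}\label{approx}
For every $Q>0$ there is a smooth real function $w^a=(\phi^a_\pm,h^a)$, defined for small $t$ and zero for $t\le0$, such that for every $s$
\begin{equation}\label{approx1}
\norm{w^a}_{H^s(t)}\le C_se^{-\Gamma_*\cG(t)/20},\qquad\norm{\cF(w^a)}_{H^s(t)}\le C_se^{-2Q\cG(t)}.
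\end{equation}
Moreover, for all large $n$,
\begin{equation}\label{approx2}
\norm{\dx h^a}_{H^0(t_n^*)}\ge e^{-3\Gamma_*\cG(t_n^*)/4}.
\end{equation}
\end{prop}

\begin{proof}
We first find $A_n\in\mathcal C_n$, for $n\ge n_1$, with $A_n=\cQ_nA_{n+1}$. For $n'>n_1$, start with a positive constant amplitude in $\mathcal C_{n'}$ and apply $\cQ_{n'-1},\dots,\cQ_{n_1}$. Put $\epsilon_n=E_n|A_n|$. By homogeneity we can choose the constant so that $\epsilon_{n_1}=1$. Lemma \ref{cone} gives
\begin{equation}\label{recursion}
E_n\epsilon_{n+1}^2\le\epsilon_n\le N_n^4E_n\epsilon_{n+1}^2 .
\end{equation}
So each $\epsilon_n$ is bounded above and below, independently of $n'$. A diagonal subsequence as $n'\to\infty$ gives the required infinite sequence. Since $n^5+\Theta_{n-1}=o(\Theta_n)$, \eqref{recursion} implies
\begin{equation}\label{size}
\log\epsilon_{n+1}=-\big(\tfrac12+o(1)\big)\Gamma_*\Theta_n .
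\end{equation}

Define a continuous weight by
\[
\wt_n=|A_{n+1}|e^{\Gamma_*(\theta_{n+1})_+}\quad\text{for }t\le t_{n+1},\qquad
\wt_n=\epsilon_{n+1}e^{\Gamma_*\theta_+/2}\quad\text{on }I_n .
\]
On $I_n$ we have $\cG=\Theta_n-\theta_n+(2+o(1))\Theta_{n-1}$ and $\wt_n^2\le\epsilon_ne^{-\Gamma_*(\Theta_n-\theta_+)}$. By \eqref{size}, it follows that
\begin{equation}\label{weight}
\wt_n\le e^{-\Gamma_*\cG/10}\quad\text{on }I_n .
\end{equation}

Put $\tilde w_j=w_{j/2}[A_n]$ for even $j$, and $\tilde w_j=0$ for odd $j$. We claim that for $t\le t_n$
\begin{equation}\label{hierarchy}
\begin{gathered}
\norm{w_j[A_{n+1}]}_{H^s(t)}+\norm{\tilde w_j}_{H^s(t)}\le N^{C_{s,j}}\wt_n^j,\\
\norm{w_j[A_{n+1}]-\tilde w_j}_{H^s(t)}\le N^{C_{s,j}}\wt_n^je^{-\Gamma_*\theta_+/2}.
\end{gathered}
\end{equation}
For $j=1$ this holds because the modes in $\cB_{n+1}$ do not grow on $I_n$. For $j=2$ it follows from \eqref{upper}, \eqref{Qerror} and \eqref{recursion}. For $j\ge3$ the two sequences obey the same recursion, and both weights in \eqref{hierarchy} have logarithmic derivative at least $\Gamma_\xi$ for every $\xi$. So the claim follows from \eqref{upper} by induction on $j$.

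Fix a large integer $j_0$, and put $w^{[n]}=\sum_{j\le2j_0}w_j[A_n]$. On $I_n$ define
\[
w^a=w^{[n+1]}+\zeta(\theta_n-\Theta_n+1)\big(w^{[n]}-w^{[n+1]}\big).
\]
These pieces fit together smoothly. The source used to define $w_1[A_{n+1}]$ vanishes on $I_n$. So Taylor's formula bounds $\cF(w^{[n+1]})$ there by $N^C\wt_n^{2j_0+1}$.

The cutoff acts only where $\theta_n\ge\Theta_n-1$. By \eqref{hierarchy}, $w^{[n]}-w^{[n+1]}$ is bounded there by $N^C(E_n^{-1/2}+\wt_n^{2j_0+1})$. On that interval $\cG=O(\Theta_{n-1})=o(\log E_n)$. With \eqref{weight} and $\log N=o(\cG)$, this proves \eqref{approx1} once $j_0$ is large. For each $s$, finitely many values of $n$ are absorbed into $C_s$.

Finally, on $[t_{n+1},t_n^*]$ the $L^2$ norm of $v[A_{n+1}]$ is at least $N^{1/2-o(1)}\epsilon_{n+1}$, by \eqref{mass}. By Lemma \ref{slow} and \eqref{hierarchy}, $\dx h^a$ differs from it by $O(N^{1/2-\nu}\epsilon_{n+1}+N^C\epsilon_{n+1}^2)$. Now \eqref{approx2} follows from \eqref{size}, since $\cG(t_n^*)\ge\Theta_n$.
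\end{proof}

\section{Non-uniqueness for the non-linear problem}

Fix $Q$ as in Proposition \ref{tame}, and let $w^a$ be given by Proposition \ref{approx}. We correct $w^a$ by a Nash-Moser iteration, in the form used by Saint Raymond \cite{SR}.

\begin{prop}\label{exact}
There exist $T'>0$ and a real $r\in\mathcal X$ such that $\cF(w^a+r)=0$ for $t\le T'$.
\end{prop}

\begin{proof}
Increase $l$ by $2$. By \eqref{approx1} and the Sobolev embedding, we can fix $T$ so small that Proposition \ref{tame} applies to $w^a+r$ whenever $\norm r_{(l)}\le1$. Put
\[
\mathcal N(r)=\cF(w^a+r)-\zeta(t/T'-1)\,\cF(w^a).
\]
We will solve $\mathcal N(r)=0$. By \eqref{approx1}, $\mathcal N(0)\to0$ in $\mathcal X$ as $T'\to0$. The constants below do not depend on $T'$.

Let $\varrho$ be a real Schwartz kernel with integral $1$ and vanishing higher moments, supported in $\{t\ge0,\ y\le0\}$. Let $\varrho_R$ be its rescaling to length $1/R$, and define
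\[
\mathcal J_Rw=\zeta(2-N(t)/R)\,\varrho_R*w .
\]
The component $h$ is convolved in $(t,x)$ only. The convolution uses only earlier times and larger $y$, so it preserves the support condition and is bounded on each $H^s(t)$. The cutoff vanishes where $N(t)\ge2R$, equals $1$ where $N(t)\le R$, and has $j$th derivative $O(R^j)$. Hence, for $s'\le s$,
\[
\norm{\mathcal J_Rw}_{(s)}\le CR^{s-s'}\norm w_{(s')},\qquad
\norm{w-\mathcal J_Rw}_{(s')}\le CR^{s'-s}\norm w_{(s)}.
\]

Set $r_0=0$ and $R_{j+1}=R_j^{3/2}$, and define
\[
\cF'(w^a+r_j)\dot w_j=-\mathcal N(r_j),\qquad r_{j+1}=r_j+\mathcal J_{R_j}\dot w_j,\qquad
\mathsf n_j=\norm{\mathcal N(r_j)}_{(l)}.
\]
As long as $\norm{r_j}_{(2l)}\le1$ and $\mathsf n_j\le1$, Proposition \ref{tame} and the Moser inequalities give
\[
\norm{\dot w_j}_{(0)}\le C\mathsf n_j,\qquad\norm{\dot w_j}_{(s)}\le C_s\big(1+\norm{r_j}_{(s+2l)}\big).
\]
So $1+\norm{r_j}_{(s+2l)}$ grows by a factor of at most $C_sR_j^{2l}$ at each step. It is therefore at most $C_s'R_j^{5l}$, uniformly in $R_0\ge2$. The new error is the sum of $\cF'(w^a+r_j)(\mathcal J_{R_j}-1)\dot w_j$ and a remainder quadratic in $\mathcal J_{R_j}\dot w_j$. Thus
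\begin{equation}\label{newton}
\mathsf n_{j+1}\le CR_j^{4l}\mathsf n_j^2+C_sR_j^{7l-s},\qquad
\norm{r_{j+1}-r_j}_{(s)}\le C_sR_j^s\,\mathsf n_j .
\end{equation}
Take $s=23l$ in the first inequality. Then take $R_0$ large, and finally take $T'$ so small that $\mathsf n_0\le R_0^{-10l}$. Induction gives $\mathsf n_j\le R_j^{-10l}$ and $\norm{r_j}_{(2l)}\le1$ for all $j$.

Suppose that $\mathsf n_j=O(R_j^{-b})$ for some $b\ge10l$. Using \eqref{newton} with $s$ large, we can replace $b$ by $(4b-8l)/3\ge b+2l/3$. Hence $\mathsf n_j$ decays faster than every power of $R_j$. By the second inequality in \eqref{newton}, $r_j$ converges in $\mathcal X$ to a zero of $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $w=w^a+r$ is smooth and vanishes for $t\le0$. So $w$ and $0$ define two smooth solutions of \eqref{pot} near the interface, with the same initial data. Since $Q\ge\Gamma_*$, we have $\norm r_{H^1(t)}\le Ce^{-\Gamma_*\cG(t)}$. Comparing with \eqref{approx2}, we see that the interface of $w$ satisfies $\norm{\dx h}_{H^0(t_n^*)}>0$ for all large $n$. For small $t$, the two solutions coincide in $|y|\ge(C_0+1)t$.

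If the fluids were exchanged in Section \ref{steady}, we now undo the half turn. We then restore gravity by replacing $\rho$, $u$ and $h$ with
\[
\rho(t,x,y+gt^2/2),\qquad u(t,x,y+gt^2/2)-gt\,e_2,\qquad h-gt^2/2 .
\]

It remains to add the walls. Keep the planar initial data near $y=0$, and extend them smoothly to $[-\ell_-,0]$ and $[0,\ell_+]$, with positive density and horizontal velocity $U_\pm$. Near the walls, take them hydrostatic with zero vertical velocity. For a short time we then have a planar solution near the interface and a stationary one near each wall. In between we use the standard local solution of the one-dimensional Euler equations. These agree on overlaps by finite speed of propagation, and together they form the first solution.

The second solution is obtained by replacing the first, near the interface, with the solution defined by $w$. For small $T$ the two agree outside that neighborhood, so the result is smooth on $[0,T]$. A nonconstant continuous function on $\mathbb T$ has a continuum of distinct translates, which proves the last assertion.
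\end{proof}

\end{document}
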